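\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem{definition}[subsection]{Definition}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand\Z{\mathbb{Z}}
\newcommand\C{\mathbb{C}}
\newcommand\G{\mathbb{G}}
\newcommand\E{\mathbb{E}}
\newcommand\PP{\mathbb{P}}
\newcommand\HH{\mathbf{H}}
\newcommand\II{\mathbf{I}}
\newcommand\TT{\mathcal{T}}
\newcommand\NN{\mathcal{N}}
\newcommand\LL{\mathcal{L}}
\newcommand\g{\mathfrak{g}}
\newcommand\s{\mathfrak{s}}
\newcommand\GL{\operatorname{GL}}
\newcommand\U{\operatorname{U}}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\tr{\operatorname{tr}}
\newcommand\rad{\operatorname{rad}}
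\newcommand\len{\operatorname{len}}
\newcommand\dist{\operatorname{dist}}
\newcommand\diag{\operatorname{diag}}
\newcommand\op{\mathrm{op}}
\newcommand\eps{\varepsilon}

\begin{document}
\title[Approximate linear groups]{Approximate unitary and linear groups:\\ an exponent independent of the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By combining a nearest-neighbour argument with entropy, we show that a $K$-approximate subgroup of $\U_n(\C)$ lies in $e^{Cn^2}K^C$ cosets of a torus, where $C$ is absolute. This confirms a suggestion of Breuillard and Green. We also show that a $K$-approximate subgroup of $\GL_n(\C)$ lies in $e^{Cn^{10}}K^C$ cosets of a nilpotent group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the way in which the structure theory of approximate groups of matrices depends on the dimension. We start with two definitions, both due to Tao, in the form in which they appear in \cite{bg3}.

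\begin{definition}[Approximate groups]
A finite subset $A$ of a group is a $K$-approximate group if $1 \in A = A^{-1}$ and $A^2 \subseteq EA$ for some symmetric set $E$ of at most $K$ elements.
\end{definition}

\begin{definition}[Control]
A finite set $A$ is $M$-controlled by a set $B$ if $|B| \leq M|A|$ and $A \subseteq EB \cap BE$ for some set $E$ of at most $M$ elements.
\end{definition}

Breuillard and Green \cite[Theorem 1.3]{bg3} proved that a $K$-approximate subgroup of the unitary group $\U_n(\C)$ is $n^{Cn^3}K^{Cn}$-controlled by an abelian approximate group. They suggested that the truth might be $O_n(K^C)$, with $C$ independent of $n$. Our first result confirms this, and also improves the factor depending on $n$.

\begin{theorem}\label{unitary-thm}
Let $K \geq 2$, and let $A \subseteq \U_n(\C)$ be a $K$-approximate group. Then there is a torus $H \leq \U_n(\C)$ such that $A$ is $e^{Cn^2}K^C$-controlled by the $2K^3$-approximate group $A^2 \cap H$.
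\end{theorem}

Here $C$ is an absolute and effectively computable constant. The exponent remains absolute when the assumption of unitarity is dropped, provided that nilpotent groups are allowed in the conclusion.

\begin{theorem}\label{linear-thm}
Let $K \geq 2$, and let $A \subseteq \GL_n(\C)$ be a $K$-approximate group. Then there is a connected nilpotent algebraic subgroup $H \leq \GL_n(\C)$ such that $A$ is $e^{Cn^{10}}K^C$-controlled by the $2K^3$-approximate group $A^2 \cap H$.
\end{theorem}

One consequence is a product theorem with the same growth exponent in every dimension.

\begin{corollary}\label{product-cor}
There is an absolute constant $c > 0$ with the following property. If a finite nonempty set $A \subseteq \GL_n(\C)$ has at most $M$ elements in any coset of a connected nilpotent subgroup, then
\[ |A^2| \geq e^{-Cn^{10}} (|A|/M)^{c} |A|. \]
For $A \subseteq \U_n(\C)$ it is enough to consider cosets of tori, and $n^{10}$ may be replaced by $n^2$.
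\end{corollary}

The first general structure theorem for approximate subgroups of $\GL_n(\C)$ was the qualitative one of Hrushovski \cite{hrushovski}. Breuillard, Green and Tao \cite[Theorem 2.5]{bgt}, building on the solvable case \cite{bg2}, obtained control by a nilpotent approximate group with a bound $K^{O_n(1)}$. The product theorem behind this was found independently by Pyber and Szab\'o \cite{ps}, and the structure theorem was extended to all fields by Eberhard, Murphy, Pyber and Szab\'o \cite{emps}. In all the polynomial bounds known to us the exponent depends on $n$, and for $\U_n(\C)$ we know of no earlier improvement to the exponent $Cn$ of \cite{bg3}. Our proofs use none of these theorems.

A separate factor depending on $n$ is necessary. The permutation matrices show that it is at least $e^{cn\log n}$; see also the example $\Z^n \rtimes \operatorname{Sym}(n)$ in \cite{emps}. We do not determine its true size, nor the best value of the exponent $C$. For genuine subgroups Theorem \ref{unitary-thm} is Jordan's theorem, with a bound of the same shape as the $25^{n^2}$ that M\"uller \cite{muller} extracts from Frobenius's argument. A bound $e^{O(n \log n)}$ is known even in that case only through the classification of finite simple groups (see \cite{collins,muller}). We shall also see in \S \ref{remarks-sec} that the exponent cannot be absolute if $H$ is required to be normalised by $A$.

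Let us describe the proof. The argument of \cite{bg3} descends through as many as $n$ centralisers, each found by a version of Solymosi's nearest-neighbour argument \cite{solymosi}, and it loses $K^C$ at each step. We use such centralisers only to start the descent. On passing to a subgroup $H$, the doubling of $A$ is divided between the cosets of $H$ and the set $AH/H$. If the share of $AH/H$ is substantial, then the step pays for itself, since less doubling is left for later steps. If not, then $AH/H$ is almost invariant, and near neighbours in the associated homogeneous spaces supply the next subgroup at a small fraction of the previous price. The losses then form a geometric series.

To make the division exact we use entropy. The entropic Ruzsa distance, its behaviour under fibring, and the idea of minimising a penalised version of it are taken from the proof of Marton's conjecture by Gowers, Green, Manners and Tao \cite{ggmt}. Near neighbours in $\U_n(\C)$ come from a weak Besicovitch property, as in \cite{bg3}. In $\GL_n(\C)$ there is no invariant metric to use, and we construct a substitute from polynomial interpolation and the isotropic position of Barthe \cite{barthe} and Forster \cite{forster}.

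\emph{Notation.} We write $c, C$ for positive absolute constants, which may change from line to line, and we assume that $n \geq 2$. Random variables take finitely many values, $\HH$ is Shannon entropy, $\II$ is mutual information, and logarithms are natural. We write $[m] = \{1,\dots,m\}$. The identity component of a group $H$ is $H^\circ$, and Lie algebras are denoted by the corresponding gothic letters.

\section{On entropy and subgroups}\label{entropy-sec}

We prove the two theorems together. In the \emph{unitary case} we put $\G = \U_n(\C)$, and Lie algebras and dimensions are real. In the \emph{linear case} we put $\G = \GL_n(\C)$, and they are complex.

We first specify the subgroups that will occur. If $\mathcal{E}$ is a unital associative algebra of endomorphisms of the Lie algebra of $\G$, then $\G_{\mathcal{E}} := \{g \in \G : \Ad g \in \mathcal{E}\}$ is a closed subgroup, algebraic in the linear case. Call a group \emph{admissible} if it lies between $\G_{\mathcal{E}}^\circ$ and $\G_{\mathcal{E}}$ for some $\mathcal{E}$. Finite intersections and identity components of admissible groups are admissible. If $G$ is connected and admissible, then the following subgroups are also admissible: the stabiliser in $G$ of a subspace of $\g$; and, when $\rho$ is the adjoint action of $G$ on a quotient of $\g$ by an ideal, the group of those $g \in G$ for which $\rho(g)$ commutes with a given family of endomorphisms.

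\begin{lemma}[Connectedness]\label{connected-lem}
Let $H$ be admissible. In the linear case $[H : H^\circ] \leq 4^{n^2}$. In the unitary case every $g \in H$ with $\Vert g - 1\Vert_{\op} \leq 1/4$ lies in $H^\circ$.
\end{lemma}
\begin{proof}
In the linear case the set $\{(g,g^{-1}) : g \in \G_{\mathcal{E}}\} \subseteq \C^{2n^2}$ is defined by quadratic equations, so it has at most $2^{2n^2}$ components by B\'ezout's theorem. In the unitary case let $v$ be the principal logarithm of $g$. Then $\ad v$ is given by the convergent logarithmic series in $\Ad g - 1$, so it lies in $\mathcal{E}$. Hence $e^{tv} \in \G_{\mathcal{E}}$ for all real $t$.
\end{proof}

In the unitary case, call a subset of $\G$ \emph{narrow} if its diameter in the operator norm is at most $1/4$. In the linear case, call every subset narrow. Define the \emph{weight} of an admissible group by
\[ w(H) := \begin{cases} \dim H + n \len(H^\circ) & \text{in the unitary case,} \\ n^8 \dim H & \text{in the linear case.} \end{cases} \]
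Here $\len$ is the greatest length of a strictly decreasing chain of closed connected subgroups. Burness, Liebeck and Shalev \cite[Theorems 1 and 2]{bls} showed that $\len(\U_n(\C)) = 2n-1$. Thus $W := w(\G)$ lies between $n^2$ and $3n^2$ in the unitary case, and equals $n^{10}$ in the linear case.

Fix a $K$-approximate group $A \subseteq \G$. By volume packing, the unit ball of the operator norm is covered by $17^{2n^2}$ balls of radius $1/8$. We may therefore fix a narrow set $A_0 \subseteq A$ with $|A_0| \geq e^{-CW}|A|$.

\begin{definition}[Triples and splittings]
A triple $\TT = (X,Y,G)$ consists of a connected admissible group $G$ and independent $A_0$-valued random variables $X, Y$, each confined to a single left coset of $G$.

A splitting of $\TT$ consists of a random variable $\omega$, coupled with $(X,Y)$, and groups $G_\omega \leq G$, such that every piece $\TT_\omega = (X_\omega, Y_\omega, G_\omega)$ is a triple. Here $(X_\omega, Y_\omega)$ is $(X,Y)$ conditioned on the value of $\omega$. The cost of the splitting is $c(\omega) := \II(X;\omega) + \II(Y;\omega)$.
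\end{definition}

Thus a splitting writes the law of $(X,Y)$ as a mixture of product measures. If each piece is split further, the result is a splitting of $\TT$ whose cost is $c(\omega)$ plus the mean of the further costs.

For a triple $\TT$ and a subgroup $H \leq G$ we put $Z := XY^{-1}$ and
\begin{align*}
D(\TT) &:= \HH(Z) - \tfrac12 \HH(X) - \tfrac12 \HH(Y) + w(G), \\
\Delta(\TT) &:= 2\log|A^2| - \HH(X) - \HH(Y) + W, \\
\lambda(H) &:= \HH(XH) + \HH(YH),
\end{align*}
where $XH$ and $YH$ are random cosets. One should think of $D$ as the doubling that remains, of $\Delta$ as the loss incurred so far, and of $\lambda(H)$ as the price of passing to $H$. We have $0 \leq D(\TT) \leq \Delta(\TT)$, and every splitting satisfies
\begin{equation}\label{defect} \E \Delta(\TT_\omega) = \Delta(\TT) + c(\omega). \end{equation}
Since conditioning reduces entropy,
\begin{equation}\label{submodular} \lambda(H \cap N') - \lambda(H) \leq \lambda(N') - \lambda(N) \qquad \text{whenever } H, N' \leq N \leq G. \end{equation}

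The basic splitting is by the pair of cosets $a = XH$, $b = YH$, and it has cost $\lambda(H)$. The variables $a,b$ are independent and $Zb = a$, so the chain rule gives
\begin{equation}\label{fibring} \II(Z;a,b) = \HH(a) + \II(Z;b) = \HH(b) + \II(Z;a). \end{equation}
For any splitting we have
\begin{equation}\label{change} D(\TT) - \E D(\TT_\omega) = \II(Z;\omega) - \tfrac12 c(\omega) + w(G) - \E w(G_\omega). \end{equation}
In particular, splitting by cosets does not increase the mean of $D$.

Let $0 < \eta \leq 1/100$ be a sufficiently small absolute constant. The constants $C$ will not depend on $\eta$ until it is fixed, in the proof of Proposition \ref{solvable-prop}. Call $\TT$ \emph{stable} if $\E D(\TT_\omega) + \eta c(\omega) \geq D(\TT)$ for every splitting. By \eqref{change}, this means that
\begin{equation}\label{stable} \II(Z;\omega) + w(G) - \E w(G_\omega) \leq (\tfrac12 + \eta) c(\omega). \end{equation}

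\begin{lemma}[Stabilisation]\label{stabilise-lem}
Every triple $\TT$ has a splitting into stable pieces with $\E D(\TT_\omega) + \eta c(\omega) \leq D(\TT)$.
\end{lemma}
\begin{proof}
Take a splitting which minimises the left-hand side. Its pieces are stable, since otherwise one of them could be split further to advantage, and comparison with the trivial splitting gives the inequality.

To see that the minimum exists, give each piece a group of least possible weight. This weight depends only on the supports of $X_\omega$ and $Y_\omega$, and does not increase when they shrink. Up to an additive constant, we are then minimising the mean of $D(\TT_\omega) - \eta\HH(X_\omega) - \eta\HH(Y_\omega)$, which is a bounded lower semicontinuous function of the two laws. By Carath\'eodory's theorem it is enough to consider mixtures of $|A_0|^2 + 2$ product measures, and those which represent the law of $(X,Y)$ form a compact set.
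\end{proof}

\begin{lemma}[Properties of stable triples]\label{stable-lem}
Let $(X,Y,G)$ be stable and let $H \leq G$. Write $a = XH$, $b = YH$ and $\lambda = \lambda(H)$.
\begin{enumerate}
\item[(i)] We have $\II(Z;a) + \II(Z;b) \leq 2\eta\lambda$. Both $\HH(a)$ and $\HH(b)$ are within $\eta\lambda$ of $\lambda/2$.
\item[(ii)] If $\PP(X \in xH) = \beta > 0$ for some $x$, then $\lambda \leq (2 + 14\eta)\log(e/\beta)$.
\item[(iii)] If $H$ is admissible, then $\lambda(H^\circ) \leq (1 + 2\eta)\lambda$ and $w(G) - w(H) \leq 2\eta\lambda$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{fibring}, $2\II(Z;a,b) = \lambda + \II(Z;a) + \II(Z;b)$ and $\HH(a) - \HH(b) = \II(Z;a) - \II(Z;b)$. So (i) follows from \eqref{stable} with $\omega = (a,b)$ and $G_\omega = G$.

For (ii), let $\omega = b$ when $X \in xH$, and let $\omega$ take a dummy value otherwise. With $G_\omega = G$ this is a splitting of cost $h + \beta\HH(b)$, where $h \leq \beta\log(e/\beta)$ is the entropy of the event $X \in xH$. On this event $b = Z^{-1}xH$, and so $\II(Z;\omega) \geq \beta\HH(b)$. Now (i) and \eqref{stable} give
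\[ (\tfrac12 - \eta)\lambda \leq \HH(b) \leq \frac{1 + 2\eta}{1 - 2\eta}\log(e/\beta), \]
which implies (ii).

For (iii) we may assume that $H \neq G$. Splitting by the cosets of $H^\circ$, with $G_\omega = H^\circ$, gives $w(G) - w(H) \leq \eta\lambda(H^\circ)$. In the unitary case $\lambda(H^\circ) = \lambda$, by Lemma \ref{connected-lem} and the narrowness of $A_0$. In the linear case the same lemma gives
\[ \lambda(H^\circ) - \lambda \leq 2n^2\log 4 \leq n^8 \leq w(G) - w(H) \leq \eta\lambda(H^\circ). \]
In either case $\lambda(H^\circ) \leq \lambda/(1-\eta)$, and both claims follow.
\end{proof}

\section{Near neighbours}\label{neighbour-sec}

Suppose that a motion $z$ carries a dense part of a finite set $P$ into a set $P'$ of similar size. Solymosi's observation is that a typical point $p$ of this part has a neighbour $q$ such that there are few possibilities for $q$ given $p$, and few for $zq$ given $zp$. We need a version for points with several coordinates, in which every coordinate receives a neighbour but the density is paid for only once.

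\begin{definition}[Systems]\label{system-def}
Let $G$ be connected and admissible. A system for $G$ is a family of transitive $G$-sets $V_1,\dots,V_m$, where $1 \leq m \leq n$, each with more than one point and with a base point $o_i$. They must all be of the same one of the following two types.
\begin{enumerate}
\item[(a)] The point $o_i$ is a subspace of $\g$ containing a matrix $h$ with $\tr h^2 \neq 0$, and $V_i$ is its orbit under conjugation. A motion is the action of an element of $G$. Two points of $V_i$ are linked if they are not orthogonal for the form $\tr(xy)$.
\item[(b)] The set $V_i$ is a group $\rho_i(G)$ with trivial centre, where $\rho_i$ is the adjoint action on a quotient of $\g$. Here $o_i = 1$ and $G$ acts on the left. A motion is given by a pair $g,g' \in G$, acting by $v \mapsto \rho_i(g)v\rho_i(g')$. Any two points are linked.
\end{enumerate}
\end{definition}

Fix a system. For $S \subseteq [m]$ let $V_S \subseteq \prod_{i \in S}V_i$ be the orbit of $o_S = (o_i)_{i \in S}$, and let $N_S$ be the stabiliser of $o_S$, which is admissible. We drop the subscript when $S = [m]$, and we write $p_S$ for the projection of a point $p$ to $V_S$. Two points of $V_S$ are \emph{linked} if they are linked in every coordinate. A subset of $V_S$ is \emph{narrow} if it lies in $\Sigma o_S$ for some narrow $\Sigma \subseteq G$. Motions act on each $V_S$, commute with the projections, and preserve both notions.

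Put $L_0 = 1$ in the unitary case and $L_0 = n^{2n}$ in the linear case. Then
\begin{equation}\label{unlinked} \text{a narrow set of pairwise unlinked points has size at most } L_0. \end{equation}
Only type (a) needs comment. In the unitary case, if $\Vert x - y\Vert_{\op} \leq 1/4$ then $\Vert xhx^{-1} - yhy^{-1}\Vert \leq \frac12\Vert h\Vert$ in the Hilbert--Schmidt norm, so $xo_i$ and $yo_i$ are linked. In the linear case choose, in each coordinate $p_i$ of a point $p$, a matrix $h_i$ with $\tr h_i^2 \neq 0$. The tensors $\bigotimes_{i \in S} h_i$ attached to pairwise unlinked points are orthogonal and non-isotropic, hence linearly independent, in a space of dimension at most $n^{2n}$.

Given $S' \subsetneq S$, a \emph{patch} is a finite narrow subset of one fibre of $V_S \rightarrow V_{S'}$. In the unitary case a patch lies in a single connected component of its fibre, by Lemma \ref{connected-lem}. All the geometry that we need is in the next lemma, whose two cases are proved in Appendices \ref{metric-app} and \ref{interpolation-app}.

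\begin{lemma}[Neighbour lists]\label{list-lem}
Let $S' \subsetneq S$. Let $L = L(S,S')$ be $3^{1 + \dim N_{S'} - \dim N_S}$ in the unitary case, and $e^{Cn^7}$ in the linear case. To every patch $P$, real number $T \geq 16$ and point $p \in P$ one can assign a set $\NN_{P,T}(p) \subseteq P$ of size at most $T$, equal to $P$ if $|P| \leq T$, so that the following holds.

Let $P_1,P_2,P_3$ be patches with $\max_j|P_j| > T$, and let $z_1,z_2,z_3$ be motions. Then every set $Q \subseteq \bigcap_j z_j^{-1}P_j$ with $|Q| > LT^{-1/4}\max_j|P_j|$ contains distinct linked points $p,q$ such that $z_jq \in \NN_{P_j,T}(z_jp)$ for $j = 1,2,3$.
\end{lemma}

The essential point is that the lists do not depend on the motions.

A \emph{witness} at $p \in V$ is a pair $\xi = (S_0, (q_i)_{i \notin S_0})$, where $S_0 \subseteq [m]$ and each $q_i \in V_i$ is distinct from $p_i$ and linked to it. A motion $z$ takes $\xi$ to a witness $z\xi$ at $zp$, with the same set $S_0$. This set will record the coordinates in which there are too few points for a neighbour to be found.

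\begin{proposition}[Simultaneous neighbours]\label{witness-prop}
Let $p$ be a random point of $V$, and let $z_1,z_2,z_3$ be motions determined by a random variable $Z$. Suppose that, for each $j$, the law $\pi_j$ of $a^j := z_jp$ has narrow support and $\II(Z;a^j) \leq \kappa$. Then there are a number $R \geq 1$ with
\[ \log R \leq C(\kappa + w(G) - w(N)) \]
and deterministic sets $\LL_j(v)$, $v \in V$, each of size at most $R$, with the following property. With probability at least $3/4$ there is a witness $\xi = (S_0,(q_i))$ at $p$ such that $z_j\xi \in \LL_j(a^j)$ for $j = 1,2,3$ and $\pi_1(a^1_{S_0}) \geq 1/R$.
\end{proposition}

Here and below a measure and its projections are denoted by the same letter.

\begin{proof}
We shall treat the coordinates in batches, and charge each batch to its own share of the mutual information.

\emph{Step 1: information.} Let $\sigma$ be the conditional law of $p$ given $Z$, and put
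\[ \iota_j(S) := \log\frac{\sigma(p_S)}{\pi_j(a^j_S)}, \qquad \eps := 10^{-3}3^{-m}. \]
Then $\iota_j(\emptyset) = 0$ and $\E\iota_j([m]) = \II(Z;a^j)$. For $S' \subseteq S$ the variable
\[ e^{\iota_j(S') - \iota_j(S)} = \pi_j(a^j_S \mid a^j_{S'})/\sigma(p_S \mid p_{S'}) \]
has mean at most $1$. In particular the negative part of $\iota_j([m])$ has mean at most $1$. By Markov's inequality, outside an event of probability at most $0.04$ we have
\begin{equation}\label{typical} \iota_j([m]) \leq 100(\kappa + 1), \qquad \iota_j(S) - \iota_j(S') \geq \log\eps \end{equation}
for all $j$ and all $S' \subseteq S$. Let $u(S,S')$ be the least positive integer which is at least $\max_j|\iota_j(S) - \iota_j(S')|$.

Given $Z$, consider the points $v \in V_S$ with $\pi_j(z_jv) > 0$ for all $j$. The \emph{heights} of such a point are the three integers $h_j = \lfloor -\log\pi_j(z_jv)\rfloor$. A \emph{partner} of $v$ is a different point which is linked to $v$ and has the same heights. For $v = p_S$, the difference $h_{j'} - h_j$ is at distance less than $2u(S,S') + 1$ from $\iota_{j'}(S') - \iota_j(S')$. Consequently:
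\begin{quote}
$(*)$ once $Z$, $p_{S'}$ and $u = u(S,S')$ are fixed, any one height of $p_S$ leaves at most $36u^2$ possibilities for the other two.
\end{quote}

\emph{Step 2: points with a partner.} Fix $S' \subsetneq S$ and an integer $u \geq 1$, and put
\[ T = T(S,S',u) := (1000 L(S,S')e^{2u}/\eps)^4. \]
Let $P_j$ be the patch of all $v \in V_S$ which lie over $a^j_{S'}$ and satisfy $\lfloor -\log\pi_j(v)\rfloor = \lfloor -\log\pi_j(a^j_S)\rfloor$. It depends only on $a^j$. Call a partner $q$ of $p_S$ \emph{listed} if $z_jq \in \NN_{P_j,T}(a^j_S)$ for every $j$; such a partner lies over $p_{S'}$. Consider the event that $u(S,S') = u$ and that $p_S$ has a partner over $p_{S'}$, but no listed partner.

Condition on $Z$ and $p_{S'}$, and sort the values of $p_S$ for which this event occurs into classes according to their heights. The patches $P_j$ are constant on a class $Q$. We have $\max_j|P_j| > T$, since otherwise every partner over $p_{S'}$ would be listed. Distinct linked points of $Q$ are partners, so Lemma \ref{list-lem} gives $|Q| \leq LT^{-1/4}|P_j|$ for some $j$. The masses of the points of $P_j$ agree to within a factor $e$, and hence
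\[ \sigma(Q \mid p_{S'}) \leq e^u\pi_j(z_jQ \mid a^j_{S'}) \leq e^{u+1}LT^{-1/4}\pi_j(P_j \mid a^j_{S'}). \]
For each $j$ the possible patches $P_j$ are disjoint, and by $(*)$ each arises from at most $36u^2$ classes. So the event has probability at most $108u^2e^{u+1}LT^{-1/4}$. The sum of this over $u$ is at most $\eps$.

\emph{Step 3: points without a partner.} Fix $S$ and $u$, and put $\delta_u := \eps/(1000L_0e^{2u})$. Consider the event that $u(S,\emptyset) = u$, that $p_S$ has no partner, and that $\pi_1(a^1_S) < \delta_u$. Condition on $Z$. By \eqref{unlinked}, at most $L_0$ points with given heights have no partner. Each relevant value of $p_S$ has conditional probability at most $e^{u - h_1}$, and $e^{-h_1} < e\delta_u$. Using $(*)$ and summing over $h_1$, we bound the probability of the event by $36u^2L_0e^u \cdot 5\delta_u$. Again the sum over $u$ is at most $\eps$.

\emph{Step 4: the witness.} There are $3^m$ pairs $S' \subseteq S$. So with probability at least $3/4$ the inequalities \eqref{typical} hold and none of the events of Steps 2 and 3 occurs. Assume this, and start with $S = [m]$.

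If $p_S$ has a partner, choose one for which the set $S' \subsetneq S$ of coordinates where it agrees with $p_S$ is maximal. By Step 2 there is a listed partner $q$ over $p_{S'}$. By maximality, $q_i \neq p_i$ for every $i \in S \setminus S'$. Record these $q_i$, and repeat with $S'$ in place of $S$. We obtain a chain $[m] = S_k \supsetneq \dots \supsetneq S_0$, possibly with $k = 0$, such that $p_{S_0}$ has no partner. We also obtain a witness $\xi = (S_0,(q_i))$ at $p$.

Write $u_0 = u(S_0,\emptyset)$, and for $1 \leq l \leq k$ write $u_l = u(S_l,S_{l-1})$ and $T_l = T(S_l,S_{l-1},u_l)$. The increments of $\iota_j$ along the chain telescope, so \eqref{typical} gives
\[ u_0 + \dots + u_k \leq C(\kappa + (k+1)n). \]
We also have
\[ (k+1)n + \log L_0 + \sum_{l=1}^k\log L(S_l,S_{l-1}) \leq C(w(G) - w(N)). \]
In the linear case this holds because $k \leq n$ and $\dim N < \dim G$. In the unitary case, the existence of a patch with two points shows that $\dim N_{S_{l-1}} > \dim N_{S_l}$. Thus $\len(G) - \len(N^\circ) \geq \max(k,1)$, while the dimensions in the sum telescope. It follows that there is a deterministic $R_0 \geq 1$, with $\log R_0 \leq C(\kappa + w(G) - w(N))$, such that $T_1 \cdots T_k \leq R_0$ and $\pi_1(a^1_{S_0}) \geq \delta_{u_0} \geq 1/R_0$.

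Finally we count the possibilities for $z_j\xi$, given only $a^j$. For each $S$ we have $\sum_{S',u}T(S,S',u)^{-1} \leq 1/2$. Hence the sum of $(T_1 \cdots T_k)^{-1}$ over all chains and all $u_1,\dots,u_k$ is at most $2$, and at most $2R_0$ such choices have $T_1 \cdots T_k \leq R_0$. For each of them, $z_j\xi$ is determined by one element from each of $k$ lists, which depend only on $a^j$ and have sizes at most $T_1,\dots,T_k$. So we may take $R = 2R_0^2$.
\end{proof}

\section{Approximate subgroups of the unitary group}\label{descent-sec}

Our aim in this section is the following statement, which holds in both cases. Theorem \ref{unitary-thm} will follow quickly from it.

\begin{proposition}\label{solvable-prop}
There is a stable triple $\TT = (X,Y,G)$ with $G$ solvable and $\Delta(\TT) \leq C(W + \log K)$.
\end{proposition}

We need two applications of Proposition \ref{witness-prop}. In proving them we translate $X$ and $Y$ on the left so that both take values in $G$. This affects neither the entropies nor the narrowness of the supports. The first application is a simultaneous form of \cite[Lemma 3.1]{bg3}, and uses the same device of multiplying on both sides.

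\begin{lemma}[Elements with large centraliser]\label{centraliser-lem}
Let $\TT = (X,Y,G)$ be stable, and let $\rho_1,\dots,\rho_m$ define a system of type \textup{(b)}. Then there are $\gamma_i \in \rho_i(G) \setminus \{1\}$ such that the admissible group
\[ H = \{g \in G : \rho_i(g)\gamma_i = \gamma_i\rho_i(g) \text{ for all } i\} \]
satisfies $\lambda(H) \leq C\Delta(\TT)$.
\end{lemma}
\begin{proof}
Let $X_1,X_2,X_3$ be independent copies of $X$, and put $Z' = (X_2X_1^{-1}, X_1^{-1}X_3)$ and $p = X_1o$. Let $z_1$ be the identity, let $z_2$ be left multiplication by $X_2X_1^{-1}$, and let $z_3$ be right multiplication by $X_1^{-1}X_3$. Then $a^j = X_jo$. The variable $Z'$ takes at most $|A^2|^2$ values, and together with any $X_j$ it determines the other two. So
\[ \II(Z';a^j) \leq \II(Z';X_j) = \HH(Z') - 2\HH(X) \leq 2\Delta(\TT), \]
and Proposition \ref{witness-prop} applies with $\log R \leq C\Delta(\TT)$.

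Fix values $x_2,x_3$ of $X_2,X_3$ for which its conclusion holds with probability at least $3/4$ over $X_1$. For $i \notin S_0$ put
\[ \gamma_i := p_i^{-1}q_i = \rho_i(x_2)^{-1}(z_2q_i), \qquad \gamma_i' := q_ip_i^{-1} = (z_3q_i)\rho_i(x_3)^{-1}. \]
There are at most $R$ possibilities for $(S_0,(\gamma_i))$, at most $R$ for $(\gamma_i')$, and then at most $R$ for $p_{S_0}$. So all these data are constant on a set of values of $X_1$ of probability at least $3/(4R^3)$. Choose $\gamma_i \neq 1$ arbitrarily for $i \in S_0$. Since $p_i\gamma_ip_i^{-1} = \gamma_i'$ for $i \notin S_0$, this set lies in one left coset of $H$. Now apply Lemma \ref{stable-lem}(ii).
\end{proof}

The second application says that, once some subspaces have been stabilised, a neighbour of each can be stabilised for very little more.

\begin{lemma}[Cheap neighbours]\label{cheap-lem}
Let $(X,Y,G)$ be stable, and let $F_1,\dots,F_m$ be the base points of a system of type \textup{(a)}, with joint stabiliser $N$. Then each $F_i$ has a $G$-conjugate $F_i' \neq F_i$, linked to it, such that the joint stabiliser $N'$ of all the $F_i$ and $F_i'$ satisfies
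\[ \lambda(H \cap N') \leq (1 + C\eta)\lambda(H) \qquad \text{for every } H \leq N. \]
\end{lemma}
\begin{proof}
By \eqref{submodular} it is enough to treat $H = N$. Write $\lambda = \lambda(N)$. By Lemma \ref{stable-lem}(iii), $1 \leq w(G) - w(N) \leq 2\eta\lambda$. Apply Proposition \ref{witness-prop} with $p = Xo$, $z_1 = 1$ and $z_2 = z_3 = Z^{-1}$, so that $a^2 = Yo$. By Lemma \ref{stable-lem}(i) we get $\log R \leq C\eta\lambda$.

By parts (ii) and (i) of that lemma, $-\log\pi_1(p)$ is always at least $\lambda/2 - 6\eta\lambda$, and its mean is at most $\lambda/2 + \eta\lambda$. So with probability at least $3/4$,
\begin{equation}\label{heavy} \pi_1(p) \geq e^{-\lambda/2 - 22\eta\lambda}. \end{equation}
Fix a value $y$ of $Y$ for which \eqref{heavy} and the conclusion of the proposition hold together with probability at least $1/2$ over $X$. The witness $X^{-1}\xi$ at $o$ equals $y^{-1}z_2\xi$, and so it lies in the fixed set $y^{-1}\LL_2(yo)$. It therefore takes a single value $\xi_0 = (S_0,(F_i')_{i \notin S_0})$ on a set $B$ of values of $X$ of probability at least $1/(2R)$.

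Let $N_1$ be the joint stabiliser of $o$ and $\xi_0$. For $x \in B$ the point $xo$ satisfies \eqref{heavy}, and $x\xi_0 \in \LL_1(xo)$. Hence $B$ meets at most $Re^{\lambda/2 + 22\eta\lambda}$ left cosets of $N_1$, one of which has probability at least $e^{-\lambda/2 - C\eta\lambda}$. Moreover some left coset of $N_{S_0}$ has probability at least $1/R$. Lemma \ref{stable-lem}(ii) now gives
\[ \lambda(N_1) \leq (1 + C_1\eta)\lambda, \qquad \lambda(N_{S_0}) \leq C_1\eta\lambda \leq \lambda/2, \]
where $C_1$ is absolute and $\eta$ is small enough.

We prove the lemma with $C = 2C_1$ by induction on $m$. If $S_0$ is empty we are done. Otherwise note that $S_0 \neq [m]$, because $\lambda > 0$. The induction hypothesis supplies $F_i'$ for $i \in S_0$, and a corresponding stabiliser $N_2 \leq N_{S_0}$ with $\lambda(N_2) - \lambda(N_{S_0}) \leq 2C_1\eta\lambda(N_{S_0}) \leq C_1\eta\lambda$. By \eqref{submodular}, the group $N' = N_1 \cap N_2$ satisfies $\lambda(N') \leq (1 + 2C_1\eta)\lambda$.
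\end{proof}

We shall apply this to the following subspaces. Let $\s_1 \oplus \dots \oplus \s_m$ be a Levi subalgebra of $\g$, with the $\s_i$ simple, and let $F_i$ be the ideal of $\g$ generated by $\s_i$. We call the $F_i$ the \emph{components} of $\g$. By consideration of rank there are at most $n$ of them, and there are none exactly when $\g$ is solvable. In the unitary case they are just the simple ideals.

\begin{lemma}[Components]\label{component-lem}
The components of $\g$ are precisely the ideals $F$ which are perfect and have $F/\rad F$ simple. Each contains a matrix $h$ with $\tr h^2 \neq 0$. If a component $F$ normalises a $\G$-conjugate $F' \neq F$ of itself, then $F$ and $F'$ are orthogonal for the trace form.
\end{lemma}
\begin{proof}
The ideal $[F_i,F_i]$ contains $\s_i$, so $F_i$ is perfect. Also $F_i \subseteq \s_i + \rad\g$, so $F_i/\rad F_i \cong \s_i$. Conversely, suppose that $F$ is a perfect ideal with $F/\rad F$ simple. Every proper ideal of $F$ is solvable, because the quotient by a non-solvable ideal is both solvable and perfect. The image of $F$ in $\g/\rad\g$ contains some $\s_i$. Then $F \cap F_i \supseteq [F,F_i]$ is a non-solvable ideal of both $F$ and $F_i$, and so $F = F_i$.

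For the other claims we recall some standard facts about a perfect Lie algebra $\mathfrak{e}$ of matrices. Its radical acts trivially on the composition factors of $\C^n$, so the trace form descends to $\mathfrak{e}/\rad\mathfrak{e}$. The simple ideals of this quotient are orthogonal, and on each of them the trace form is a positive multiple of the Killing form. Call this multiple the index. Taking $\mathfrak{e} = F$ gives the matrix $h$.

Now take $\mathfrak{e} = F + F'$, in which $F'$ is an ideal. Since $F \cap F'$ is a proper ideal of $F$, it is solvable. Thus $\mathfrak{e}/\rad\mathfrak{e} = \s' \oplus \s''$, where $\s'$ is the image of $F'$, and a Levi subalgebra $\s$ of $F$ projects isomorphically onto $\s''$. Suppose that the projection of $F$ to $\s'$ is nonzero. Its kernel is then solvable, and as $\s \cong \s'$, the algebra $\s$ also projects isomorphically onto $\s'$. The index of $\s$ is then the sum of the indices of $\s'$ and $\s''$. This is impossible, because conjugacy of $F$ and $F'$ makes the indices of $\s$ and $\s'$ equal. So $F$ maps into $\s''$, which is orthogonal to $\s'$.
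\end{proof}

Say that an admissible subgroup $H \leq G$ \emph{breaks} $G$ if $\mathfrak{h}$ contains no component of $\g$. The next lemma is the heart of the proof: the whole descent costs little more than its first step.

\begin{lemma}[Descent]\label{descent-lem}
Let $\TT = (X,Y,G)$ be stable, and suppose that $H$ breaks $G$. Then $\TT$ has a splitting into stable triples with solvable groups, of cost at most $2\lambda(H) + 5D(\TT)/\eta$.
\end{lemma}
\begin{proof}
We use induction on $\dim G$. If $G$ is solvable, take the trivial splitting. Otherwise $\dim H < \dim G$. Put $s = \lambda(H^\circ)$. Split $\TT$ by the cosets of $H^\circ$, giving each piece the group $H^\circ$, and then apply Lemma \ref{stabilise-lem} to each piece. The result is a splitting into stable triples $\TT_\omega$ with $G_\omega \leq H^\circ$. Its cost is $s + t$, where $t \geq 0$ and
\begin{equation}\label{paid} \E D(\TT_\omega) + \eta t \leq D(\TT). \end{equation}
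We keep the notation $\lambda$ for prices in $\TT$, and write $\lambda_\omega$ for prices in $\TT_\omega$.

We first find, for each $\omega$, a subgroup $H_\omega$ which breaks $G_\omega$ and satisfies
\begin{equation}\label{next} \lambda(H_\omega) \leq (1 + C\eta)\lambda(G_\omega). \end{equation}
If $G_\omega$ is solvable, take $H_\omega = G_\omega$. Otherwise let $F_1,\dots,F_m$ be the components of $\g_\omega$. None of them is an ideal of $\g$, since by Lemma \ref{component-lem} it would then be a component of $\g$ inside $\mathfrak{h}$. So they define a system of type (a) for $G$, with $G_\omega \leq N$. Apply Lemma \ref{cheap-lem} to $\TT$, and put $H_\omega = G_\omega \cap N'$. Then \eqref{next} holds. By Lemma \ref{component-lem}, $F_i$ does not normalise $F_i'$, and so $H_\omega$ breaks $G_\omega$.

Next we bound $s' := \E\lambda_\omega(H_\omega)$, by testing the stability of $\TT$ against an auxiliary splitting. Let $\tilde Y$ be a copy of $Y$ independent of $(X,\omega)$, and put
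\[ \tilde Z = X\tilde Y^{-1}, \qquad \theta = (\omega, XH_\omega, \tilde YH_\omega). \]
Given $\theta$, the variables $X$ and $\tilde Y$ are independent. So $\theta$, with all groups equal to $G$, is a splitting of the stable triple $(X,\tilde Y,G)$. Its cost is
\[ \II(X;\omega) + \HH(XH_\omega \mid \omega) + \HH(\tilde YH_\omega \mid \omega). \]
On the other hand,
\begin{align*}
\II(\tilde Z;\theta) &\geq \II(\tilde Z; \tilde YG_\omega \mid \omega) + \II(\tilde Z; XH_\omega, \tilde YH_\omega \mid \omega, \tilde YG_\omega) \\
&\geq \HH(\tilde YG_\omega \mid \omega) + \HH(XH_\omega \mid \omega).
\end{align*}
For the first term we used that $\omega$ determines $XG_\omega$, so that $\omega$ and $\tilde Z$ determine $\tilde YG_\omega$. For the second we used \eqref{fibring}. Insert these two formulae into \eqref{stable}, do the same with $X$ and $Y$ exchanged, and add. This gives
\[ \E\lambda(G_\omega) + s' \leq (\tfrac12 + \eta)\big(s + t + s' + \E\lambda(H_\omega)\big). \]
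By \eqref{next} and the inequality $\lambda(G_\omega) \geq s$, we deduce for small $\eta$ that
\[ (\tfrac12 - \eta)s' \leq (\tfrac12 + \eta)(s + t) - (\tfrac12 - C\eta)s, \]
and hence that
\begin{equation}\label{contraction} s' \leq 2t + C\eta s. \end{equation}

Finally, apply the induction hypothesis to each $\TT_\omega$ and $H_\omega$. By \eqref{contraction} and \eqref{paid}, the resulting splitting of $\TT$ has cost at most
\[ s + t + 2s' + \frac{5}{\eta}\E D(\TT_\omega) \leq (1 + C\eta)s + \frac{5}{\eta}D(\TT). \]
Lemma \ref{stable-lem}(iii) gives $s \leq (1 + 2\eta)\lambda(H)$. So the induction closes if $\eta$ is smaller than a suitable absolute constant.
\end{proof}

\begin{proof}[Proof of Proposition \ref{solvable-prop}]
Fix $\eta$ small enough for Lemmas \ref{cheap-lem} and \ref{descent-lem}. The triple with group $\G$ in which $X$ and $Y$ are uniform on $A_0$ has $\Delta \leq C(W + \log K)$. Lemma \ref{stabilise-lem} splits it into stable pieces at cost at most $\Delta/\eta$. By \eqref{defect}, one piece $\TT = (X,Y,G)$ still has $\Delta(\TT) \leq C(W + \log K)$.

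If $G$ is solvable we are done. Otherwise apply Lemma \ref{centraliser-lem} to the actions $\rho_i$ of $G$ on the simple factors $\s_i$ of $\g/\rad\g$. Their images are adjoint groups, and so have trivial centre. The resulting group $H$ breaks $G$: if $\mathfrak{h}$ contained the $i$th component, then $\rho_i(H) = \rho_i(G)$ and $\gamma_i$ would be central. Lemma \ref{descent-lem} now gives a splitting of cost at most $C\Delta(\TT)$, and by \eqref{defect} one of its pieces is as required.
\end{proof}

It remains to return from entropy to sets.

\begin{lemma}\label{control-lem}
Let $\TT = (X,Y,G)$ be a triple, let $H \leq G$, and put $M = e^{\Delta(\TT) + \lambda(H)}$. Then $B = A^2 \cap H$ is a $2K^3$-approximate group which $2K^2M$-controls $A$.
\end{lemma}
\begin{proof}
The intersection of $A^2$ with any subgroup is a $2K^3$-approximate group \cite[Lemma 3.3]{bg3}, and $|B| \leq |A^2| \leq K|A|$. Since $\HH(X \mid XH) \geq \HH(X) - \lambda(H) \geq \log(|A|/M)$, some left coset of $H$ contains at least $|A|/M$ elements of $A$. Thus $|B| \geq |A|/M$. Let $E \subseteq A$ contain one element from each left coset of $H$ which meets $A$. Then $|E||B| \leq |A^3| \leq K^2|A|$, so $|E| \leq K^2M$. Finally $A \subseteq EB$, and taking inverses gives $A \subseteq BE^{-1}$.
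\end{proof}

\begin{proof}[Proof of Theorem \ref{unitary-thm}]
The group $G$ in Proposition \ref{solvable-prop} is compact, connected and solvable, so it is a torus. Apply Lemma \ref{control-lem} with $H = G$, noting that $\lambda(G) = 0$ and $W \leq 3n^2$.
\end{proof}

\section{Approximate subgroups of the general linear group}\label{nilpotent-sec}

In the linear case we must still pass from a solvable group to a nilpotent one. This takes one further use of each of Lemmas \ref{centraliser-lem} and \ref{cheap-lem}.

\begin{lemma}\label{nilpotent-lem}
In the linear case, let $\TT = (X,Y,G)$ be stable with $G$ solvable. Then $G$ has a connected nilpotent algebraic subgroup $H$ with $\lambda(H) \leq C\Delta(\TT)$.
\end{lemma}
\begin{proof}
Write $G = T \ltimes U$, with $T$ an algebraic torus and $U$ unipotent. Among the characters of $T$ occurring in $\mathfrak{u}/[\mathfrak{u},\mathfrak{u}]$, choose a maximal multiplicatively independent family $\chi_1,\dots,\chi_m$. Then $m \leq n$. The torus $T_0 = (\bigcap_i\ker\chi_i)^\circ$ acts trivially on a $T$-invariant complement to $[\mathfrak{u},\mathfrak{u}]$. This complement generates $\mathfrak{u}$, so $T_0$ centralises $U$ and $T_0U$ is nilpotent. We may therefore assume that $m \geq 1$.

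Regard the $\chi_i$ as characters of $G$. It is enough to find an admissible $H_2 \leq G$, on which they all are trivial, with $\lambda(H_2) \leq C\Delta(\TT)$. Indeed $H = H_2^\circ$ then lies in $T_0U$, and Lemma \ref{stable-lem}(iii) bounds $\lambda(H)$.

For each $i$, a one-dimensional quotient of $U$ of weight $\chi_i$ gives a homomorphism $\rho_i$ from $G$ onto the group of invertible affine maps of $\C$, with linear part $\chi_i$. The affine group is connected and has trivial centre, so its adjoint representation is faithful. The $\rho_i$ may therefore be viewed as a system of type (b). Let $\gamma_i$ and $H_1$ be the elements and the group given by Lemma \ref{centraliser-lem}.

If $\gamma_i$ is a translation, then $\chi_i$ is trivial on $H_1$. If this happens for all $i$, take $H_2 = H_1$. For each remaining $i$, the map $\gamma_i$ has a unique fixed point $x_i \in \C$, which $\rho_i(H_1)$ also fixes. Let $F_i \subseteq \g$ be the Lie algebra of the stabiliser of $x_i$ in $G$. Its conjugates correspond bijectively and equivariantly to the points of $\C$. It contains a conjugate of $\mathfrak{t}$, and hence a nonzero diagonalisable matrix $h$ with integer eigenvalues, for which $\tr h^2 \neq 0$. So these $F_i$ define a system of type (a), with $H_1 \leq N$.

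Apply Lemma \ref{cheap-lem}, and put $H_2 = H_1 \cap N'$. Then $\lambda(H_2) \leq C\Delta(\TT)$. For each remaining $i$ the group $\rho_i(H_2)$ fixes two points of $\C$, and so it is trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{linear-thm}]
Combine Proposition \ref{solvable-prop} with Lemmas \ref{nilpotent-lem} and \ref{control-lem}, and recall that $W = n^{10}$.
\end{proof}

\section{On small doubling and normality}\label{remarks-sec}

\begin{proof}[Proof of Corollary \ref{product-cor}]
Put $K = 2|A^2|/|A|$. By \cite[Theorem 4.6]{tao}, a set with $|A^2| \leq K|A|$ is covered by $K^C$ left translates of a $K^C$-approximate group. By Theorem \ref{linear-thm}, $A$ is therefore covered by $e^{Cn^{10}}K^C$ cosets of a connected nilpotent group. So $|A| \leq e^{Cn^{10}}K^CM$, which rearranges to the claim. For unitary $A$, use Theorem \ref{unitary-thm} instead.
\end{proof}

\emph{Remark.} By \cite[Corollary 1.4]{bg3}, a $K$-approximate subgroup of $\U_n(\C)$ lies in $n^{Cn^4}K^{Cn^2}$ cosets of a torus which it normalises. In contrast with our theorems, the exponent there has the correct order of magnitude. The following example is in the spirit of Pyber's example in the symmetric group (see \cite{emps}). Let $\zeta \in \C$ have modulus one and infinite order, let $r$ be a large integer, and put
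\[ B = \{\diag(\zeta^{k_1},\dots,\zeta^{k_n}) : |k_i| \leq r^i\}, \qquad g = \frac{1}{\sqrt 2}\begin{pmatrix} 1 & 1 \\ 1 & -1 \end{pmatrix} \oplus I_{n-2}. \]
Let $A$ consist of $B$, $g$ and the matrices $\tau$ of the adjacent transpositions. The sets $B^2$, $B\tau$ and $Bg$ are covered by $3^n$, $O(r)$ and $O(r^3)$ left translates of $B$ respectively. So $A$ is a $K$-approximate group with $K = O_n(r^3)$.

The closure of $\langle A\rangle$ contains the diagonal torus, the permutation matrices and a second maximal torus. Its complexified Lie algebra therefore contains one root space, and hence all of them, so this closure is $\U_n(\C)$. It follows that every nilpotent subgroup of $\GL_n(\C)$ normalised by $A$ consists of scalars. But $A$ meets at least $r^{n(n+1)/2 - 1} \geq K^{cn^2}$ cosets of the scalars.

\appendix

\section{Neighbour lists from metric geometry}\label{metric-app}

Here we prove Lemma \ref{list-lem} in the unitary case. The argument is the weak Besicovitch argument of \cite[Appendix A]{bg3}, carried out in the fibre itself so that only the dimension $d = \dim N_{S'} - \dim N_S$ enters.

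The Hilbert--Schmidt norm gives $N_{S'}^\circ$ a bi-invariant Riemannian metric. This induces the quotient distance
\[ \dist(go_S, q) = \min\{\Vert v\Vert : v \in \mathfrak{n}_{S'},\ ge^vo_S = q\} \]
on each connected component of each fibre of $V_S \rightarrow V_{S'}$. Motions preserve these distances; in type (b) this uses the normality of $N_S$ and $N_{S'}$. A minimising $v$ is orthogonal to $\mathfrak{n}_S$, so it lies in a fixed Euclidean space of dimension $d$. The exponential map is $1$-Lipschitz on skew-Hermitian matrices, and so
\begin{equation}\label{lipschitz} \dist(ge^vo_S, ge^{v'}o_S) \leq \Vert v - v'\Vert. \end{equation}

\begin{proof}[Proof of Lemma \ref{list-lem}, unitary case]
Let $\NN_{P,T}(p)$ consist of those $q \in P$ for which the closed ball $\overline{B}(p,\dist(p,q))$ contains at most $T$ points of $P$. This set has size at most $T$, and it equals $P$ if $|P| \leq T$.

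Let $Q$ be as in the lemma. It has at least two points, and any two are linked, by \eqref{unlinked}. For $p \in Q$ let $p^*$ be a nearest other point of $Q$, and put $r_p = \dist(p,p^*)$.

We claim that no point $x = go_S$ lies in more than $3^d$ of the balls $\overline{B}(p,r_p)$. Write the centre of each ball containing $x$ as $p = ge^{v_p}o_S$, with $v_p$ minimising. For distinct centres $p,q$, \eqref{lipschitz} gives
\[ \Vert v_p - v_q\Vert \geq \dist(p,q) \geq \max(r_p,r_q) \geq \max(\Vert v_p\Vert, \Vert v_q\Vert). \]
So the nonzero $v_p$ make angles of at least $\pi/3$ with one another. The open balls of radius $1/2$ about the origin and about the points $v_p/\Vert v_p\Vert$ are thus disjoint, and they lie in a ball of radius $3/2$. Hence at most $3^d - 1$ of the $v_p$ are nonzero, and the claim follows.

Summing over $x \in z_j^{-1}P_j$, we get $\sum_{p \in Q}|z_j^{-1}P_j \cap \overline{B}(p,r_p)| \leq 3^d|P_j|$. So $z_jp^* \notin \NN_{P_j,T}(z_jp)$ for at most $3^d|P_j|/T$ points $p$. Since $|Q| > 3^{d+1}\max_j|P_j|/T$, some $p$ avoids all three exceptional sets, and we take $q = p^*$.
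\end{proof}

\section{Neighbour lists from interpolation}\label{interpolation-app}

Here we prove Lemma \ref{list-lem} in the linear case. The statement was suggested by polynomial partitioning \cite{guth-katz,walsh}, but the proof uses only linear algebra. Rescaling followed by a rank bound for a Gram matrix was used in incidence geometry by Barak, Dvir, Wigderson and Yehudayoff \cite{bdwy}, and raising the entries of such a matrix to a power is a device of Alon \cite{alon}. For a different recent use of interpolation in an incidence problem, see Lewko \cite{lewko}.

Put $M = 2n^3$. We identify a point of $V_S$ with a subspace of $\C^M$ of some fixed dimension $k$. In type (a) this is the direct sum of its coordinates, and in type (b) it is the direct sum of their graphs. Motions are then induced by elements of $\GL_M(\C)$. Let $v_p \in \bigwedge^k\C^M$ be a Pl\"ucker vector of $p$. For a finite set $Q$ and an integer $E \geq 1$ put
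\[ h_E(Q) := \dim\operatorname{span}\{v_p^{\otimes E} : p \in Q\}, \]
and call $Q$ \emph{$E$-independent} if $h_E(Q) = |Q|$. Both notions are invariant under motions. If the $v_p$ are scaled to lie in an affine hyperplane missing the origin, then $h_E(Q)$ is the dimension of the space of functions on $Q$ given by polynomials of degree at most $E$. In particular it is nondecreasing in $E$.

We need three facts, none of which we claim as new. The third is a weak form of the theorems of Barthe \cite{barthe} and Forster \cite{forster}.

\begin{lemma}\label{interpolation-lem}
\mbox{}
\begin{enumerate}
\item[(i)] For all integers $j,E \geq 1$ we have $h_{jE}(Q) \leq (jM)^{M^2}h_E(Q)$.
\item[(ii)] If $B_i$ is $E_i$-independent for each $i$, then $\bigcup_iB_i$ is $\sum_i(E_i + 1)$-independent.
\item[(iii)] Suppose that a family of vectors in a finite-dimensional complex space is a union of $t$ linearly independent families. Then there is a Hermitian inner product for which their normalisations $u$ satisfy $\sum_u|\langle u,x\rangle|^2 \leq 2t$ for every unit vector $x$.
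\end{enumerate}
\end{lemma}
\begin{proof}
(i) In suitable coordinates every subspace in $Q$ is the graph of an $(M-k) \times k$ matrix. The Pl\"ucker coordinates become the minors of this matrix, which include $1$ and the entries. So if $f(E)$ is the dimension of the space of functions on $Q$ given by polynomials of degree at most $E$ in the entries, then $f(E) \leq h_E(Q) \leq f(ME)$. Fix a graded monomial order, and call a monomial standard if it is not the leading monomial of a polynomial vanishing on $Q$. Then $f(E)$ counts the standard monomials of degree at most $E$, and divisors of standard monomials are standard. Dividing all exponents by $jM$ and rounding down shows that $f(jME) \leq (jM)^{M^2}f(E)$.

(ii) Work in an affine hyperplane as above, and let $p \in \bigcup_iB_i$. Take an affine function $\ell$ which vanishes at $p$ and at no other point of the union. Take $g_i$ of degree at most $E_i$ which agrees with $1/\ell$ on $B_i \setminus \{p\}$. Then $\prod_i(1 - g_i\ell)$ is $1$ at $p$ and $0$ at the other points.

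(iii) By adding vectors we may assume that each of the $t$ families is a basis. For positive definite Hermitian matrices $J$ put $\Phi(J) = \sum_v\log(v^*Jv) - t\log\det J$. Hadamard's inequality, applied to each basis, shows that $\Phi$ is bounded below. Choose an inner product for which $\Phi$ is within $1/4$ of its infimum. Replacing $\langle v,v\rangle$ by $\langle v,v\rangle - \frac12|\langle v,x\rangle|^2$ halves the determinant, and so
\[ -\tfrac14 \leq \sum_u\log\big(1 - \tfrac12|\langle u,x\rangle|^2\big) + t\log 2 \leq -\tfrac12\sum_u|\langle u,x\rangle|^2 + t\log 2. \qedhere \]
\end{proof}

\begin{proof}[Proof of Lemma \ref{list-lem}, linear case]
Put $t = \lfloor\sqrt T\rfloor \geq 4$. We divide a patch $P$ into \emph{layers} $\Lambda_0, \Lambda_1, \dots$. To form $\Lambda_l$, remove a maximal $2^l$-independent subset from what is left of $P$, and do this $t$ times in succession. The vectors $v_p^{\otimes 2^l}$ of the points that remain lie in the span of those from each of the $t$ removed sets. Therefore
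\begin{equation}\label{layers} |\Lambda_0| \leq 2^Mt, \qquad h_{2^l}(\Lambda_{l+1}) \leq |\Lambda_l|/t. \end{equation}
By Lemma \ref{interpolation-lem}(iii) each layer has an inner product for which the normalisations $u_p$ of the vectors $v_p^{\otimes 2^l}$ satisfy
\begin{equation}\label{isotropic} \sum_{q \in \Lambda_l}|\langle u_p,u_q\rangle|^2 \leq 2t \qquad (p \in \Lambda_l). \end{equation}
The angle $\arccos|\langle u_p,u_q\rangle|$ is a metric on the layer. If $|P| \leq T$ put $\NN_{P,T}(p) = P$. Otherwise let $\NN_{P,T}(p)$ consist of the points in the layer of $p$ at angle at most $\pi/4$ from $p$. By \eqref{isotropic} there are at most $4t \leq T$ of them.

Now let $P_j$ and $z_j$ be as in the lemma, and write $\Pi = \max_j|P_j| > t^2$. Suppose that $Q \subseteq \bigcap_jz_j^{-1}P_j$ contains no pair of the required kind. For $p \in Q$ let $l_j(p)$ be the index of the layer of $P_j$ containing $z_jp$. The set $Q$ is covered by the sets
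\[ Q_{j,l} = \{p \in Q : l_j(p) = \max(l_1(p),l_2(p),l_3(p)) = l\}. \]
By \eqref{layers}, $|Q_{j,0}| \leq 2^Mt \leq 2^M\Pi/t$. Fix $j$ and $l \geq 1$, and put
\begin{equation}\label{h-def} h := h_{2^{l-1}}(Q_{j,l}) \leq |\Lambda_{l-1}(P_j)|/t. \end{equation}

We first discard the points whose three layers are far apart. Let $r = \lceil\log_2t\rceil + 3$. By Lemma \ref{interpolation-lem}(ii), in any patch the union of the layers of index at most $l - r$ is $2^{l-1}$-independent, because $t\sum_{i=0}^{l-r}(2^i + 1) \leq t2^{l-r+2} \leq 2^{l-1}$. So at most $2h$ points of $Q_{j,l}$ have $l_i(p) \leq l - r$ for some $i$. The other points fall into at most $r^2$ classes, on each of which $(l_1,l_2,l_3)$ is constant.

Fix a class. For $p$ in it, let $u^i_p$ be the unit vector attached to $z_ip \in P_i$. Give the class the metric which is the maximum of the three angles, and let $Q'$ be a maximal subset whose points are at mutual distance more than $\pi/8$. Any two points $p,q$ in a closed ball of radius $\pi/8$ satisfy $z_iq \in \NN_{P_i,T}(z_ip)$ for all $i$. So distinct points of such a ball are unlinked, and by \eqref{unlinked} the class has at most $L_0|Q'|$ points.

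To bound $|Q'|$, choose an integer $1 \leq \nu \leq C\log t$ with $2t\cos^{2(\nu-1)}(\pi/8) \leq 1$, and consider the Gram matrix
\[ \Gamma_{pq} = \prod_{i=1}^3\langle u^i_p,u^i_q\rangle^\nu \qquad (p,q \in Q'). \]
Its diagonal entries are $1$. By separation and \eqref{isotropic}, $\sum_{q \neq p}|\Gamma_{pq}|^2 \leq 1$ for each $p$. The Cauchy--Schwarz inequality for its eigenvalues then gives
\[ \operatorname{rank}\Gamma \geq (\tr\Gamma)^2/\tr(\Gamma^2) \geq |Q'|/2. \]
On the other hand, $\bigotimes_i(u^i_p)^{\otimes\nu}$ is a scalar multiple of the image of $v_p^{\otimes E}$ under a linear map independent of $p$, where $E = \nu(2^{l_1} + 2^{l_2} + 2^{l_3}) \leq 6\nu 2^{l-1}$. By Lemma \ref{interpolation-lem}(i),
\[ \operatorname{rank}\Gamma \leq h_E(Q') \leq (6\nu M)^{M^2}h. \]

We conclude that $|Q_{j,l}| \leq (2 + 2r^2L_0(6\nu M)^{M^2})h$. Sum this over $j$ and $l$, using \eqref{h-def} and the disjointness of the layers, to get
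\[ |Q| \leq L_0(CM\log t)^{M^2 + 2}\,\Pi/t. \]
Finally $(\log t)^d \leq (2d)^d\sqrt t$ for every $d \geq 1$, and $t \geq \frac12\sqrt T$. Hence
\[ |Q| \leq e^{CM^2\log M}T^{-1/4}\Pi \leq e^{Cn^7}T^{-1/4}\Pi, \]
as required.
\end{proof}

\end{document}
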